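\documentclass[12pt,a4paper]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\TT}{\mathbb T}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\C}{\mathrm C}
\newcommand{\per}{\sigma_{\mathrm{per}}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Cyclicity of the peripheral spectrum]{Cyclicity of the peripheral spectrum of positive operators on Banach lattices}
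\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the peripheral spectrum of every positive operator $T$ on a complex Banach lattice is cyclic, with no growth condition on the powers or the resolvent of $T$. Cyclicity holds with multiplicities: if $r(T)=|\lambda|=1$, then the algebraic multiplicity of $\lambda$, finite or not, is at most that of $\lambda^k$ for each $k\in\ZZ$. We also show that the peripheral spectrum is monotone among positive operators of equal spectral radius, and that the boundary spectrum of the generator of every positive $C_0$-semigroup is additively cyclic. The missing norm bounds are replaced by order estimates against a regulator.
\end{abstract}

\maketitle

\section{Introduction and preliminaries}

By the work of O.~Perron and G.~Frobenius, the unimodular eigenvalues of a nonnegative matrix with spectral radius one form a union of finite groups. In the 1960s, G.-C.~Rota \cite{Rot61}, H.~P.~Lotz \cite{Lot68}, H.-J.~Krieger \cite{Kri69} and others carried this theory over to positive operators $T$ on Banach lattices. Since then it has been asked whether the peripheral spectrum of $T$ is always \emph{cyclic}, that is, whether
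\[
|\lambda|=1,\quad r(T)\lambda\in\sigma(T)\qquad\Longrightarrow\qquad r(T)\lambda^k\in\sigma(T)\quad\text{for all }k\in\ZZ.
\]
Lotz and Krieger proved this when $(t-r(T))(t-T)^{-1}$ stays bounded as $t\searrow r(T)$. It is enough that this bound holds on the quotients of a finite chain of closed invariant ideals \cite[Theorem V.4.9]{Sch74}, and no bound is needed for lattice homomorphisms \cite{Sch71}. The strongest results known to us are those of J.~Gl\"uck \cite{Glu16,Glu18}. He treats operators with certain bounded weighted means, and operators whose eigenvectors or resolvent obey further growth conditions. Both papers record the general question as open, and we are not aware of a later solution. Growth conditions also appear in the cyclicity theorem for semigroup generators due to G.~Greiner \cite{Gre81}, see \cite[Chapter C-III]{AGG86}, and in the theorem of F.~R\"abiger and M.~Wolff \cite{RW97} on the peripheral spectrum of dominated operators.

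Our aim is to answer the question affirmatively and to remove the growth conditions from all three theorems. If $r(T)=|\lambda|=1$ and $Tx=\lambda x$, then the defect $T|x|-|x|$ is positive. The classical proofs use a growth condition to reach a space in which this defect vanishes. We keep the defect. As in the work of M.~Kandi\'c and M.~Kaplin \cite{KK20}, an error can be measured against a positive vector, called a regulator, instead of a norm, and such order estimates can stand in for a uniform bound that is not available. It turns out that the defect belonging to $\lambda$ regulates the defects belonging to all powers $\lambda^k$. Two further ingredients are classical. Conjugation by the signum of an eigenvector goes back to H.~Wielandt \cite{Wie50} and Rota, and Lemma~\ref{two constants} is a quantitative instance of E.~Vesentini's subharmonicity of the spectral radius \cite{Ves68}.

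In Section~\ref{sec:type} we introduce operator sequences of positive type, which let us treat operators and resolvents together. The regulator estimates are proved in Section~\ref{sec:reg}. Section~\ref{sec:cyc} contains the solution of the cyclicity problem (Theorem~\ref{cyclic}), together with its version for dominated operators and a list of all possible peripheral spectra. In Section~\ref{sec:mult} we extend the theorem of F.~Niiro and I.~Sawashima \cite{NS66} from the spectral radius to an arbitrary peripheral Riesz point, and deduce cyclicity with multiplicities (Theorem~\ref{mult}). Resolvent positive operators and semigroup generators are the subject of Section~\ref{sec:res}.

We now fix notation and collect the standard facts that we need. Throughout, $X$ is a complex Banach lattice, $X_+$ is its positive cone and $\TT$ is the unit circle. The dual $X'$ is a Dedekind complete Banach lattice. For $S\in\cL(X)$ we write $S'$ for the adjoint, $r(S)$ for the spectral radius, $R(z,S)=(z-S)^{-1}$ for the resolvent and $\per(S)=\sigma(S)\cap r(S)\TT$ for the \emph{peripheral spectrum}. The norm and the spectral radius of $S$ modulo compact operators are $\|S\|_e$ and $r_e(S)$.

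Each $S\in\cL(X)$ decomposes uniquely as $S=\re S+i\im S$, where $\re S$ and $\im S$ are real operators, i.e., they map real vectors to real vectors. Since complex conjugation on $X$ is isometric, we have $\|\re S\|\le\|S\|$ and $\|\re S\|_e\le\|S\|_e$. If $P$ and $Q$ are positive and $|w|\le1$, then $|(P+wQ)x|\le(P+Q)|x|$ for all $x\in X$. Hence
\begin{equation}\label{dom}
\|(P+wQ)^n\|\le\|(P+Q)^n\|\qquad(n\in\NN).
\end{equation}

A sequence $(x_n)$ converges \emph{relatively uniformly} to $x$ with \emph{regulator} $v\in X_+$ if $|x_n-x|\le\varepsilon_nv$ for some scalars $\varepsilon_n\to0$. By Kakutani's theorem, the ideal $X_v$ generated by $v\ne0$ is lattice isomorphic to some $\C(K)$, with $v$ corresponding to the constant function $1$. If $X$ is Dedekind complete, then the clopen sets form a base of $K$. A positive operator is \emph{irreducible} if $\{0\}$ and $X$ are its only closed invariant ideals. For unexplained terminology we refer to \cite{Sch74}.

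\section{Sequences of positive type}\label{sec:type}

In this section we introduce an operator analogue of positive definite sequences and show that it is stable under the operations used later. Positive definite sequences with values in a Banach lattice have been studied by B.~de Pagter and A.~R.~Schep \cite{dPS95}.

\begin{defn}
A sequence $\cA=(A_j)_{j\in\ZZ}$ in $\cL(X)$ is \emph{of positive type} if the operator
\[
p(\cA):=\sum_jp_jA_j
\]
is positive for each trigonometric polynomial $p(z)=\sum_jp_jz^j$ with $p\ge0$ on $\TT$. We write $\cB\preceq\cA$ if $\cB$ and $\cA-\cB$ are both of positive type.
\end{defn}

\begin{ex}\label{basic}
If $T\ge0$ and $\zeta\in\TT$, then $\cA=(\zeta^jT)_j$ is of positive type, since $p(\cA)=p(\zeta)T$. In particular, this applies to constant positive sequences.
\end{ex}

Sums, nonnegative multiples, termwise adjoints and termwise norm limits of sequences of positive type are again of positive type. If $(A_j)_j$ is of positive type and $\zeta\in\TT$, then so are $(\zeta^jA_j)_j$ and $(A_{-j})_j$, as one sees by replacing $p(z)$ with $p(\zeta z)$ and $p(\bar z)$. We write $\cA\cB$ for the termwise product $(A_jB_j)_j$.

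\begin{lemma}\label{permanence}
Let $\cA$ and $\cB$ be of positive type.
\begin{enumerate}[\upshape(a)]
\item The product $\cA\cB$ is of positive type.
\item If $\cB_1\preceq\cA_1$ and $\cB_2\preceq\cA_2$ are two pairs of sequences, then $\cB_1\cB_2\preceq\cA_1\cA_2$.
\item For each $k\in\ZZ$ we have $\re A_k=\frac12(A_k+A_{-k})$, $\,-A_0\le\re A_k\le A_0$ and $r(A_k)\le r(A_0)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Fix $p\ge0$ and let $N$ exceed its degree. For each $\zeta\in\TT$ the operators
\[
\sum_jp_j\zeta^jA_j\qquad\text{and}\qquad\sum_{|l|<N}\Bigl(1-\frac{|l|}N\Bigr)\zeta^{-l}B_l
\]
are positive, the second one because the Fej\'er kernel is nonnegative. Integrating their product over $\TT$ gives $\sum_jp_j(1-|j|/N)A_jB_j\ge0$. Now let $N\to\infty$.

(b) Apply (a) to $\cB_1\cB_2$ and to $\cA_1\cA_2-\cB_1\cB_2=(\cA_1-\cB_1)\cA_2+\cB_1(\cA_2-\cB_2)$.

(c) A real-valued trigonometric polynomial $p$ is a difference of two nonnegative ones, so $p(\cA)$ is a real operator. Hence $\frac12(A_k+A_{-k})$ and $\frac1{2i}(A_k-A_{-k})$ are real, and therefore they are equal to $\re A_k$ and $\im A_k$. The polynomials $1\pm\re z^k$ and $1\pm\im z^k$ show that both operators lie between $-A_0$ and $A_0$. Each of them is thus of the form $P-Q$ with $P,Q\ge0$ and $P+Q=A_0$, so \eqref{dom} yields $\|A_k\|\le2\|A_0\|$. By (a), the same estimate applies to $(A_j^n)_j$. Hence $\|A_k^n\|\le2\|A_0^n\|$ for all $n$.
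\end{proof}

The next lemma provides the familiar signum operator. We build it by relatively uniform approximation, which makes its positive type evident.

\begin{lemma}\label{signum}
Let $X$ be Dedekind complete and $0\ne x\in X$. Then there is an invertible isometry $U\in\cL(X)$ such that $U|x|=x$ and $(U^j)_j$ is of positive type.
\end{lemma}

\begin{proof}
Put $v=|x|$ and identify $X_v$ with $\C(K)$. Then $x$ becomes a unimodular function $h$. Given $n\in\NN$, choose a partition of $K$ into clopen sets $K_1,\dots,K_d$ and numbers $u_a\in\TT$ with $|h-u_a|\le2^{-n}$ on $K_a$. Let $P_a$ be the projection onto the band of $X$ generated by the indicator function of $K_a$. Put $P_0=I-\sum_{a\ge1}P_a$, $u_0=1$ and
\[
U_n=\sum_{a=0}^du_aP_a.
\]
Then $U_n^j=\sum_au_a^jP_a$ for all $j\in\ZZ$. So $U_n$ and $U_n^{-1}$ are contractions, and $(U_n^j)_j$ is of positive type by Example~\ref{basic}. Moreover $|U_nv-x|\le2^{-n}v$. Passing to the common refinement of two partitions, we see that
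\[
|U_n^{\pm1}y-U_m^{\pm1}y|\le(2^{-n}+2^{-m})|y|\qquad(y\in X).
\]
Hence $(U_n)$ and $(U_n^{-1})$ converge in operator norm, and $U=\lim_nU_n$ has the required properties.
\end{proof}

\section{Regulator estimates}\label{sec:reg}

In this section we show that if one term $A_k$ of a sequence of positive type has small norm, then $1$ is not an approximate eigenvalue of $A_1$. Of the powers of $A_0$ we use only that $r(A_0)\le1$. We start with an operator form of a classical inequality for positive definite sequences.

\begin{lemma}\label{regulator}
If $\cB\preceq\cA$ and $k\in\ZZ$, then
\[
0\le A_0-\re A_k\le(k^2+2)(A_0-\re B_1).
\]
\end{lemma}

\begin{proof}
The first inequality is part of Lemma~\ref{permanence}(c). For $z\in\TT$ we have $|1-z^k|\le|k|\,|1-z|$, and squaring gives $1-\re z^k\le k^2(1-\re z)$. We apply this inequality to $\cB$, and the inequality $1-\re z^k\le2$ to $\cA-\cB$. Adding the results, we obtain
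\[
A_0-\re A_k\le k^2(B_0-\re B_1)+2(A_0-B_0).
\]
The operators $B_0-\re B_1$ and $A_0-B_0$ are positive and their sum is $A_0-\re B_1$.
\end{proof}

In particular, if $v\in X_+$ and $B_1v=v$, then the single vector $A_0v-v$ regulates all the defects $A_0v-\re A_kv$. To exploit this we need a bound for the powers of operators on the segment between $\re A_k$ and $A_0$. The essential norm is included for use in Section~\ref{sec:mult}.

\begin{lemma}\label{two constants}
For each $w_0\in[0,1)$ and $M\ge1$ there exists $\theta\in(0,1)$ with the following property. Let $\|\cdot\|_*$ be the operator norm or the essential norm, and let $P,Q$ be positive operators with $\|P+Q\|\le M$ and $\|P-Q\|_*\le\frac14$. Then
\[
\|(P+w_0Q)^n\|_*\le2^{-\theta n}\,\|(P+Q)^n\|^{1-\theta}\qquad(n\in\NN).
\]
\end{lemma}

\begin{proof}
Let $\kappa$ be the Poisson measure on $\TT$ for the point $w_0$. Put
\[
\Gamma=\{w\in\TT:|1+w|\le1/(4M)\}\qquad\text{and}\qquad\theta=\kappa(\Gamma).
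\]
Since $\|Q\|\le M$, for $w\in\Gamma$ we have
\[
\|P+wQ\|_*\le\|P-Q\|_*+|1+w|\,\|Q\|\le\tfrac12.
\]
Let $\Phi$ be a linear functional on $\cL(X)$ with $|\Phi(S)|\le\|S\|_*$ for all $S$, and consider the polynomial $f(w)=\Phi((P+wQ)^n)$. We have $|f|\le2^{-n}$ on $\Gamma$, and $|f|\le\|(P+Q)^n\|$ on $\TT$ by \eqref{dom}. As $\log|f|$ is subharmonic,
\[
|f(w_0)|\le\exp\int_\TT\log|f|\,d\kappa\le2^{-\theta n}\|(P+Q)^n\|^{1-\theta}.
\]
The Hahn--Banach theorem finishes the proof.
\end{proof}

\begin{prop}\label{lower bound}
Let $X$ be Dedekind complete, $\cB\preceq\cA$ and $r(A_0)\le1$. If $\|A_k\|\le\frac14$ for some $k\in\ZZ$, then there is a constant $C$ such that
\[
\|x\|\le C\|x-B_1x\|\qquad(x\in X).
\]
\end{prop}

\begin{proof}
Put $c=k^2+2$, $w_0=1-2/c$ and $M=\max\{1,\|A_0\|\}$, and take $\theta$ from Lemma~\ref{two constants}. Since $r(A_0)\le1$, the root test shows that
\[
C:=\sum_{n=0}^\infty2^{-\theta n}\|A_0^n\|^{1-\theta}<\infty.
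\]
Note that $C$ has been fixed before any vector is chosen.

Let $x\ne0$, put $v=|x|$ and take $U$ from Lemma~\ref{signum}. Define
\[
\widetilde A_j=U^{-j}A_jU^j\qquad\text{and}\qquad\widetilde B_j=U^{-j}B_jU^j.
\]
By Lemma~\ref{permanence}(b) we have $\widetilde\cB\preceq\widetilde\cA$, and clearly $\widetilde A_0=A_0$. By Lemma~\ref{permanence}(c), the operators
\[
P=\tfrac12(A_0+\re\widetilde A_k)\qquad\text{and}\qquad Q=\tfrac12(A_0-\re\widetilde A_k)
\]
are positive. They satisfy $P+Q=A_0$ and $\|P-Q\|\le\|\widetilde A_k\|=\|A_k\|\le\frac14$. Consider the positive operator
\[
W=P+w_0Q=A_0-c^{-1}(A_0-\re\widetilde A_k).
\]
Lemma~\ref{two constants} gives $\sum_{n\ge0}\|W^n\|\le C$, and Lemma~\ref{regulator} gives $W\ge\re\widetilde B_1$. Hence
\[
v-Wv\le v-\re(\widetilde B_1v)\le e,\qquad\text{where }e:=|v-\widetilde B_1v|.
\]
Applying the positive operator $(I-W)^{-1}=\sum_nW^n$, we find that $x$ is dominated by a single regulator:
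\[
|x|\le\sum_{n=0}^\infty W^ne.
\]
Finally, $v-\widetilde B_1v=U^{-1}(x-B_1x)$, so that $\|e\|=\|x-B_1x\|$. Taking norms proves the claim.
\end{proof}

\section{The peripheral spectrum}\label{sec:cyc}

We are ready to solve the cyclicity problem. We first prove a statement on sequences of positive type, which we will use again in Section~\ref{sec:res}.

\begin{thm}\label{master}
Let $X$ be a complex Banach lattice, $\cB\preceq\cA$ and $r(A_0)\le1$. If $\lambda\in\sigma(B_1)\cap\TT$, then $\lambda^k\in\sigma(A_k)$ for each $k\in\ZZ$.
\end{thm}

\begin{proof}
Taking adjoints preserves spectra and the relation $\preceq$, so we may assume that $X$ is Dedekind complete. Since $0\le B_0\le A_0$, Lemma~\ref{permanence}(c) gives $r(B_1)\le r(B_0)\le1$. Thus $\lambda$ lies in the boundary of $\sigma(B_1)$, and so it is an approximate eigenvalue of $B_1$.

Assume that $\lambda^k\notin\sigma(A_k)$ for some $k$. Since $r(A_k)\le1$, the spectrum of $\lambda^{-k}A_k$ is a compact subset of the closed unit disc which omits $1$. At every point $z\ne1$ of that disc we have $|1+z|<2$. Hence $\frac12(I+\lambda^{-k}A_k)$ has spectral radius less than $1$. For $N\in\NN$ put
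\[
F_j=\Bigl(\frac{I+\lambda^{-j}A_j}2\Bigr)^N\qquad\text{and}\qquad G_j=\Bigl(\frac{I+\lambda^{-j}B_j}2\Bigr)^N\qquad(j\in\ZZ),
\]
and fix $N$ so large that $\|F_k\|\le\frac14$. We have $(G_j)_j\preceq(F_j)_j$ by Lemma~\ref{permanence}(b), and $r(F_0)\le1$ by the spectral mapping theorem. By Proposition~\ref{lower bound}, the operator $I-G_1$ is bounded below. This is impossible, because an approximate eigenvector of $B_1$ for $\lambda$ is an approximate eigenvector of $G_1$ for $1$.
\end{proof}

\begin{thm}\label{cyclic}
Let $X$ be a complex Banach lattice.
\begin{enumerate}[\upshape(i)]
\item The peripheral spectrum of every positive operator on $X$ is cyclic.
\item If $0\le S\le T$ and $r(S)=r(T)$, then $\per(S)\subseteq\per(T)$.
\end{enumerate}
\end{thm}

\begin{proof}
Both assertions are trivial when $r(T)=0$, so we may rescale to $r(T)=1$. If $0\le S\le T$, then the constant sequences $B_j=S$ and $A_j=T$ satisfy $\cB\preceq\cA$. By Theorem~\ref{master}, $\lambda\in\sigma(S)\cap\TT$ implies $\lambda^k\in\sigma(T)$ for all $k\in\ZZ$. Take $S=T$ to obtain (i), and $k=1$ to obtain (ii).
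\end{proof}

This determines which sets occur as peripheral spectra.

\begin{cor}
A set $\Lambda\subseteq\TT$ is the peripheral spectrum of a positive operator with spectral radius $1$ if and only if $\Lambda=\TT$ or $\Lambda$ is a nonempty finite union of finite subgroups of $\TT$.
\end{cor}

\begin{proof}
By Theorem~\ref{cyclic}, such a peripheral spectrum is a nonempty closed union of subgroups. If it is not $\TT$, it omits an open arc. Only finitely many subgroups of $\TT$ omit a given arc, and they are finite. Conversely, the listed sets are the spectra of the shift on $\ell^2(\ZZ)$ and of permutation matrices.
\end{proof}

Theorem~\ref{master} also applies to joint spectra. The \emph{joint spectrum} of commuting operators $T_1,\dots,T_d$ is understood here as the set of all tuples $(\chi(T_1),\dots,\chi(T_d))$, where $\chi$ is a character of the closed unital algebra $\mathfrak A$ which they generate.

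\begin{cor}
Let $T_1,\dots,T_d$ be commuting positive operators with spectral radii at most $1$. If $(\lambda_1,\dots,\lambda_d)\in\TT^d$ belongs to their joint spectrum, then so does $(\lambda_1^k,\dots,\lambda_d^k)$ for each $k\in\ZZ$.
\end{cor}

\begin{proof}
The sequence $A_j=d^{-1}\sum_l\lambda_l^{-j}T_l$ is of positive type, and $r(A_j)\le1$ by commutativity. The number $1$ is a boundary point of the spectrum of $A_1$ in $\mathfrak A$, so $1\in\sigma(A_1)$. Theorem~\ref{master} with $\cB=\cA$ yields $1\in\sigma(A_k)$. Hence $\chi(A_k)=1$ for some character $\chi$. Since $|\chi(T_l)|\le1$, this forces $\chi(T_l)=\lambda_l^k$ for all $l$.
\end{proof}

The lattice structure cannot be dispensed with, even in finite dimensions.

\begin{ex}
Order $\RR^3$ by a circular cone. The rotation by an angle $\alpha$ about the axis of the cone is positive and has spectrum $\{1,e^{i\alpha},e^{-i\alpha}\}$. For $\alpha=\pi/2$ this set is not cyclic.
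\end{ex}

\section{Multiplicities}\label{sec:mult}

In this section we count peripheral spectral values with multiplicity. For $\mu\in\CC$ we put $m(\mu,T)=0$ if $\mu\notin\sigma(T)$. If $\mu$ is an isolated point of $\sigma(T)$, then $m(\mu,T)$ denotes the rank of its spectral projection, and otherwise $m(\mu,T)=\infty$. We call $\mu$ a \emph{Riesz point} if $0<m(\mu,T)<\infty$. A Riesz point is a pole of the resolvent and does not belong to the spectrum of $T$ modulo compact operators.

We use two known results, for which we refer to \cite[Sections V.4 and V.5]{Sch74}.
\begin{enumerate}
\item[(KR)] If $W\ge0$ and $r_e(W)<r(W)$, then $W'\psi=r(W)\psi$ for some nonzero positive functional $\psi$. Indeed, $r(W)$ is then a pole of the resolvent, and the leading Laurent coefficient is positive. This is a form of the Krein--Rutman theorem.
\item[(NS)] If $T$ is irreducible and $r(T)=1$ is a pole of the resolvent, then $\per(T)$ is a finite group and $m(\nu,T)=1$ for each $\nu\in\per(T)$. This is the theorem of Niiro and Sawashima \cite{NS66}; see \cite[Theorems V.5.2 and V.5.4]{Sch74}.
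\end{enumerate}
The following lemma is standard, and we include its short proof.

\begin{lemma}\label{additive}
Let $r(T)\le1$ and $\mu\in\TT$. Let $J$ be a closed invariant subspace, and denote by $T/J$ the induced operator on $X/J$. Then
\[
m(\mu,T)=m(\mu,T|_J)+m(\mu,T/J).
\]
If $\mu$ is a Riesz point of $T$ with spectral projection $\Pi$, then $\Pi J=J\cap\Pi X$, and this space has dimension $m(\mu,T|_J)$.
\end{lemma}

\begin{proof}
We have $\sigma(T)\subseteq\sigma(T|_J)\cup\sigma(T/J)$. So if $\mu$ is an accumulation point of $\sigma(T)$, both sides are infinite. Otherwise a punctured disc around $\mu$ lies in the resolvent set of $T$. The space $J$ is invariant under $R(z,T)$ for $|z|>1$, and by the identity theorem also for all $z$ in the punctured disc. There the resolvents of $T|_J$ and $T/J$ are induced by $R(z,T)$. Hence their spectral projections at $\mu$ are induced by that of $T$, and the ranks add up.
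\end{proof}

We now show that in (NS) any peripheral Riesz point can take the place of the spectral radius. The argument follows that of Proposition~\ref{lower bound}, with the essential norm in place of the operator norm.

\begin{thm}\label{irreducible}
Let $T$ be a positive irreducible operator with $r(T)=1$. If some $\mu\in\TT$ is a Riesz point of $T$, then $\per(T)$ is a finite group and $m(\nu,T)=1$ for each $\nu\in\per(T)$.
\end{thm}

\begin{proof}
\emph{Step 1: an irreducible part of $T'$.} Let $\Pi$ be the spectral projection of $T$ at $\mu$, and let $J\ne\{0\}$ be a closed $T'$-invariant ideal of $X'$. The annihilator of $J$ in $X$ is a proper closed $T$-invariant ideal, so it is zero. Thus $J$ is weak$^*$ dense. The projection $\Pi'$ is weak$^*$ continuous and has finite rank, so $\Pi'X'=\Pi'J$. By Lemma~\ref{additive}, $\Pi'X'\subseteq J$.

Consequently, the intersection $Y$ of all such ideals $J$ contains $\Pi'X'$. It is a Dedekind complete Banach lattice, and $S=T'|_Y$ is irreducible. Moreover, $r(S)=1$ and $\mu$ is a Riesz point of $S$.

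\emph{Step 2: a positive fixed vector of $S$.} Choose $0\ne y\in Y$ with $Sy=\mu y$ and put $v=|y|$, so that $Sv\ge v$. Lemma~\ref{signum} provides $U\in\cL(Y)$ with $Uv=y$. The spectrum of $S$ modulo compact operators lies in the closed unit disc and omits $\mu$. Hence there is $N\ge1$ such that the sequence
\[
A_j=U^{-j}\Bigl(\frac{I+\mu^{-j}S}2\Bigr)^NU^j\qquad(j\in\ZZ)
\]
satisfies $\|A_1\|_e\le\frac14$. This sequence is of positive type, $r(A_0)\le1$ and $A_1v=v$. Put
\[
P=\tfrac12(A_0+\re A_1),\qquad Q=\tfrac12(A_0-\re A_1),\qquad W=P+\tfrac12Q.
\]
The operators $P$ and $Q$ are positive, and therefore
\begin{equation}\label{sandwich}
2^{-N-1}S\le\tfrac12A_0\le W\le A_0.
\end{equation}
Since $W=\frac34A_0+\frac14\re A_1$ and $S^nv\ge v$ for all $n$, we also have
\begin{equation}\label{defect}
Wv-v=\tfrac34(A_0v-v)\ge\tfrac34\cdot2^{-N}(Sv-v)\ge0.
\end{equation}
From \eqref{sandwich} and \eqref{defect} we get $r(W)=1$. On the other hand, Lemma~\ref{two constants} with $w_0=\frac12$ gives $r_e(W)\le2^{-\theta}<1$. By (KR), there is a nonzero positive $\psi\in Y'$ with $W'\psi=\psi$. The proper closed ideal $\{f\in Y:\psi(|f|)=0\}$ is $S$-invariant by \eqref{sandwich}, so it is zero. Applying $\psi$ to \eqref{defect} now shows that $Sv=v$.

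\emph{Step 3: rotation symmetry of $T$.} We have found a nonzero positive functional $v\in X'$ with $T'v=v$. It is strictly positive because $T$ is irreducible. Let $0\ne x\in X$ satisfy $Tx=\mu x$. The positive vector $T|x|-|x|$ is annihilated by $v$, so $T|x|=|x|$. The ideal $X_{|x|}$ is thus invariant, and hence dense.

Identify $X_{|x|}$ with $\C(K)$. Then $T1=1$, and $x$ becomes a unimodular function $h$ with $Th=\mu h$. For $s\in K$, the functional $g\mapsto(Tg)(s)$ is a probability measure under which $h$ has the unimodular mean $\mu h(s)$. This measure is therefore concentrated on the set where $h=\mu h(s)$. It follows that
\[
T(hg)=\mu h\,Tg\qquad(g\in\C(K)).
\]
Multiplication by $h$ preserves moduli, so it extends to an invertible isometry of $X$. Hence $T$ is similar to $\mu T$, and $m(1,T)=m(\mu,\mu T)=m(\mu,T)$. So $1$ is a Riesz point of $T$, and (NS) applies.
\end{proof}

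The main result of this section refines Theorem~\ref{cyclic}(i). For $k=0$ it recovers the theorem of Lotz and Schaefer \cite{LS68} that the whole peripheral spectrum consists of Riesz points as soon as $r(T)$ is one.

\begin{thm}\label{mult}
Let $T$ be a positive operator on a complex Banach lattice with $r(T)\le1$. Then
\[
m(\lambda,T)\le m(\lambda^k,T)\qquad\text{for all }\lambda\in\TT\text{ and }k\in\ZZ.
\]
In particular, the set of unimodular spectral values which are not Riesz points is cyclic.
\end{thm}

\begin{proof}
Put $\mu=\lambda^k$. We may assume that $n=m(\mu,T)$ is finite. We use induction on $n$, for all Banach lattices and operators simultaneously. The case $n=0$ follows from Theorem~\ref{cyclic}(i).

Let $n\ge1$ and let $\Pi$ be the spectral projection of $T$ at $\mu$. Suppose first that some closed invariant ideal $J$ satisfies $0<\dim\Pi J<n$. Then the induction hypothesis applies to $T|_J$ and $T/J$, and Lemma~\ref{additive} gives the claim.

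Otherwise, each closed invariant ideal either contains $\Pi X$ or is annihilated by $\Pi$. Let $J_+$ be the intersection of all ideals of the first kind. Let $J_-$ be the closure of the sum of all ideals of the second kind that are contained in $J_+$. Then $J_+$ is of the first kind, $J_-$ is of the second kind, and no closed invariant ideal lies strictly between them. Hence $T$ induces an irreducible operator $T_0$ on $J_+/J_-$. By Lemma~\ref{additive},
\[
m(\mu,T_0)=n\qquad\text{and}\qquad m(\mu,T|_{J_-})=m(\mu,T/J_+)=0.
\]
The case $n=0$ shows that $m(\lambda,T|_{J_-})=m(\lambda,T/J_+)=0$, and Theorem~\ref{irreducible} shows that $m(\lambda,T_0)\le1$. One more application of Lemma~\ref{additive} yields $m(\lambda,T)\le1\le n$.
\end{proof}

\section{Resolvent positive operators}\label{sec:res}

In this section we turn to continuous time. A closed operator $G$ on $X$, not necessarily densely defined, is \emph{resolvent positive} if $R(t,G)$ exists and is positive for all large real $t$; see \cite{Are87}. Generators of positive $C_0$-semigroups are of this kind. We write $s(G)=\sup\{\re z:z\in\sigma(G)\}$ for the spectral bound. When $s(G)$ is finite, we call $\sigma(G)\cap(s(G)+i\RR)$ the \emph{boundary spectrum}.

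\begin{thm}\label{generators}
Let $G$ and $H$ be resolvent positive operators with $R(t,H)\le R(t,G)$ for all large $t$, and let $s(G)$ be finite. If $\alpha\in\RR$ and $s(G)+i\alpha\in\sigma(H)$, then
\[
s(G)+ik\alpha\in\sigma(G)\qquad\text{for all }k\in\ZZ.
\]
\end{thm}

\begin{proof}
After a shift we may assume that $s(G)=0$. Choose $\omega\ge0$ with $0\le R(t,H)\le R(t,G)$ for all $t>\omega$. For these $t$, the spectral mapping theorem for resolvents gives
\[
r(R(t,H))\le r(R(t,G))\le1/t.
\]
So the discs $\{z:|z-t|<t\}$ lie in the resolvent set of $H$, and they cover the open right half-plane.

Fix $x\in X_+$ and $x'\in X'_+$, and let $f$ be one of the two functions
\[
z\mapsto\langle R(z,H)x,x'\rangle,\qquad z\mapsto\langle(R(z,G)-R(z,H))x,x'\rangle.
\]
The $n$-th derivative of a resolvent $R(z)$ is $(-1)^nn!\,R(z)^{n+1}$. Hence $(-1)^nf^{(n)}\ge0$ on $(\omega,\infty)$ for all $n\ge0$. By Bernstein's theorem \cite[Chapter IV]{Wid41}, such a function is the Laplace transform of a positive measure $\nu$ on $[0,\infty)$. By the identity theorem, the representation is valid for $\re z>\omega$. Fix $t>\omega$. For each trigonometric polynomial $p\ge0$ we obtain
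\[
\sum_jp_jf(t+ij\alpha)=\int_{[0,\infty)}e^{-t\tau}p(e^{-i\alpha\tau})\,d\nu(\tau)\ge0.
\]
As $x$ and $x'$ were arbitrary, the sequences
\[
A_j=tR(t+ij\alpha,G)\qquad\text{and}\qquad B_j=tR(t+ij\alpha,H)
\]
satisfy $\cB\preceq\cA$. We have $r(A_0)\le1$, and $1\in\sigma(B_1)$ because $i\alpha\in\sigma(H)$. Theorem~\ref{master} gives $1\in\sigma(A_k)$, which means that $ik\alpha\in\sigma(G)$.
\end{proof}

\begin{cor}
Let $G$ generate a positive $C_0$-semigroup on a complex Banach lattice and let $s(G)>-\infty$. Then the boundary spectrum of $G$ is additively cyclic: if it contains $s(G)+i\alpha$, then it contains $s(G)+i\alpha\ZZ$. If the semigroup is eventually norm continuous, then $s(G)$ is the only point of the boundary spectrum.
\end{cor}

\begin{proof}
The first assertion is Theorem~\ref{generators} with $H=G$. For an eventually norm continuous semigroup, the part of $\sigma(G)$ in any closed right half-plane is compact \cite[Theorem II.4.18]{EN00}. So the boundary spectrum is nonempty and bounded, and by the first assertion it contains no point $s(G)+i\alpha$ with $\alpha\ne0$.
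\end{proof}

\section*{Further remarks}

Our results concern spectral values and algebraic multiplicities. They do not produce eigenvectors, and this is unavoidable, since the peripheral point spectrum of a positive operator need not be cyclic; examples are discussed in \cite{Glu16}. Note also that Theorem~\ref{generators} uses only the resolvent, so it covers positive semigroups whose growth bound is strictly larger than the spectral bound.

\end{document}
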